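# Abundance of ergodic measures and minimal sets of prescribed Hausdorff dimension without conformality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be a hyperbolic ergodic measure of a $C^{1+\alpha}$ diffeomorphism in any dimension. We prove that every $t\in[0,\dim_H\mu)$ is the Hausdorff dimension both of an ergodic measure and of its support, which is a uniquely ergodic hyperbolic set. No conformality, domination or genericity is assumed. Hence, for every Axiom A diffeomorphism, the dimensions of ergodic measures form an interval, which misses at most one of the values taken by invariant measures. This value can be missed: we construct a $C^\infty$ Axiom A diffeomorphism of $S^3$ with no ergodic measure of maximal dimension, and a $C^\infty$ planar repeller with no ergodic measure of full dimension.

## 1 Introduction

In this paper $M$ is a closed Riemannian manifold of dimension $m$, and $f$ is a $C^{1+\alpha}$ diffeomorphism of $M$. We write $\mathcal M_f(M)$ and $\mathcal M^e_f(M)$ for its invariant and ergodic probability measures, and $\rho$ for a convex metric inducing the weak* topology. A measure is *hyperbolic* if it has no zero Lyapunov exponent. Put
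$$\mathcal D(f)=\{\dim_H\mu:\mu\in\mathcal M_f(M)\},\qquad \mathcal D^e(f)=\{\dim_H\mu:\mu\in\mathcal M^e_f(M)\}.$$

One way to measure the abundance of ergodic measures is to ask which values an invariant takes on them.

For **entropy**, Katok's horseshoe theorem [K, KM] shows that every value below the entropy of a hyperbolic ergodic measure occurs. Lin and Tian [LT] showed that without hyperbolicity this fails in every dimension $m\ge3$.

For **dimension**, much less is known. There are three lines of work.

- *Intermediate dimensions.* Dong, Hou and Tian [DHT, Theorem G] obtained all intermediate values for average conformal diffeomorphisms, whose ergodic measures have one positive and one negative exponent. Rego and Varandas [RV] treat certain flows by means of conformal horseshoes.
- *Approximation by horseshoes.* Dimension versions of Katok's theorem are known on surfaces [M], for SRB measures [WQC], and for singular value dimensions of repellers [CPZ].
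- *Measures of maximal dimension.* They exist on mixing hyperbolic basic sets of surfaces [BW]; see [Bu] for general smooth surface diffeomorphisms. Gatzouras and Peres [GP] conjectured that expanding repellers carry an ergodic measure of full dimension. Das and Simmons [DS] disproved this in $\mathbb R^3$, and showed that their mechanism does not occur for planar diagonal carpets. Morris and Sert [MS] gave an affine iterated function system with no measure of maximal dimension.

Dong, Hou and Tian asked the following.

**Question 1** ([DHT, Question 2]). Is $\mathcal D^e(f)=\mathcal D(f)$ for a typical diffeomorphism?

In the average conformal case, dimension is a continuous function of the entropy and two integrals, and the argument of [DHT] rests on this. In general, dimension also depends on the entropies along the fast stable and unstable manifolds. It can then jump even when the measures, their entropies and their exponents all converge (Remark 5.3). We show that it has the intermediate value property all the same.

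### 1.1 Intermediate Hausdorff dimension

**Theorem A.** *Let $\mu$ be a hyperbolic ergodic measure of $f$, let $0\le t<\dim_H\mu$, and let $\zeta>0$. There is a compact hyperbolic set $K$ in the $\zeta$-neighborhood of $\operatorname{supp}\mu$ such that $f|_K$ is minimal and uniquely ergodic, and its invariant measure $\nu$ satisfies*
$$\dim_HK=\dim_H\nu=t,\qquad \rho(\nu,\mu)<\zeta .$$

**Corollary A.** *Let $f$ satisfy Axiom A and put $D=\sup\mathcal D^e(f)$. Then*
$$[0,D)\subset\mathcal D^e(f)\subset\mathcal D(f)=[0,D].$$
*So $\mathcal D^e(f)=\mathcal D(f)$ if and only if $f$ has an ergodic measure of maximal dimension.*

**Corollary B.** *Suppose that $f$ has an absolutely continuous hyperbolic ergodic measure, as every conservative Anosov diffeomorphism does. Then $\mathcal D^e(f)=\mathcal D(f)=[0,m]$, and every number in $[0,m]$ is the Hausdorff dimension of a compact invariant set.*

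**Remark 1.1.** Some hyperbolicity is needed in Theorem A: a minimal translation of $\mathbb T^2$ has $\mathcal D^e=\{2\}$.

### 1.2 Measures of maximal dimension

The endpoint in Corollary A can really be missing.

**Theorem B.**

1. *There is a $C^\infty$ expanding map near a repeller $J\subset\mathbb R^2$, conjugate on $J$ to the full shift on three symbols, such that*
$$\dim_H\nu<\dim_HJ=\sup_{\nu'\text{ ergodic}}\dim_H\nu'$$
*for every ergodic measure $\nu$ on $J$. The map can be taken arbitrarily $C^\infty$-close to a piecewise affine map whose repeller is a self-affine carpet.*
2. *There is a $C^\infty$ Axiom A diffeomorphism $F$ of $S^3$ with $\mathcal D^e(F)=[0,D)$ and $\mathcal D(F)=[0,D]$, where $D=\frac{\log3}{\log4}+\frac{\log3}{\log5}$.*

Item 1 disproves the existence part of the Gatzouras–Peres conjecture in the plane, where we know of no earlier repeller with this property. Item 2 shows that the theorem of Barreira and Wolf [BW] does not extend to dimension three.

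**Remark 1.2.** For Axiom A diffeomorphisms these results settle the equality in Question 1 except at the single value $D$, and show that it can fail there. We do not decide whether $D$ is attained for a *typical* such diffeomorphism.

### 1.3 Dimension-dense horseshoes

Theorem A comes from the following refinement of Katok's theorem. For a hyperbolic ergodic measure $\mu$ of positive entropy, let $\lambda^u$ be its least positive exponent and $-\lambda^s$ its greatest negative one. Put
$$c(\mu)=\frac1{\lambda^u}+\frac1{\lambda^s}.$$
Horseshoes and the Hausdorff content $\mathcal H^t_\infty$ are defined in Section 2.1.

**Theorem C.** *Let $\mu$ be a hyperbolic ergodic measure with $h_\mu(f)>0$, and let $\zeta>0$. There is a horseshoe $\Lambda$ in the $\zeta$-neighborhood of $\operatorname{supp}\mu$ with the following properties.*

1. *$h_{top}(f,\Lambda)>h_\mu(f)-\zeta$, and $\rho(\nu,\mu)<\zeta$ for every invariant measure $\nu$ on $\Lambda$.*
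2. *Every ergodic measure $\nu$ on $\Lambda$ satisfies*
$$\dim_H\nu\ge\dim_H\mu-c(\mu)\big(h_\mu(f)-h_\nu(f)\big)-\zeta .$$
3. *$\mathcal H_\infty^{\dim_H\mu+\zeta}(\Lambda)<\zeta$.*

*If $\mu$ is carried by a horseshoe $\Lambda'$, one can take $\Lambda\subset\Lambda'$.*

Item 2 is one-sided: when entropy is lowered, dimension cannot fall abruptly, although it may jump up. This is enough for our purpose. Among the measures of dimension greater than $t$, one of almost least entropy must have dimension close to $t$. We repeat this choice inside nested horseshoes.

The proof of item 2 is a nonuniform counterpart of the upper semicontinuity of entropy along expanding foliations [HHW, Y]. Nested horseshoes are used to realize entropies in [HLTYZ].

**Outline of the paper.** Section 2 collects the results we quote. Section 3 proves Theorem C. Section 4 deduces Theorem A and its corollaries. Section 5 proves Theorem B.

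## 2 Preliminaries

### 2.1 Hausdorff dimension and horseshoes

The content $\mathcal H^t_\infty(Y)$ is the infimum of $\sum_i(\operatorname{diam}U_i)^t$ over countable covers $(U_i)$ of $Y$. Then
$$\dim_HY=\inf\{t:\mathcal H^t_\infty(Y)=0\},\qquad \dim_H\mu=\inf\{\dim_HY:\mu(Y)=1\}.$$

A *horseshoe* is a compact hyperbolic set $\Lambda=\bigcup_{k=0}^{N-1}f^k\Lambda_0$ such that $f^N|_{\Lambda_0}$ is conjugate to a full shift on at least two symbols. Bernoulli measures give ergodic measures on $\Lambda$ of every entropy in $[0,h_{top}(f,\Lambda)]$. Since $f|_\Lambda$ is expansive, entropy is upper semicontinuous on its invariant measures.

### 2.2 Entropy along fast unstable manifolds

For $\chi>0$ and $\ell\ge0$ define
$$D_\chi(x,y)=\sup_{n\ge0}e^{n\chi}d(f^{-n}x,f^{-n}y),\qquad D^\ell_\chi(x,y)=\max_{0\le k\le\ell}e^{(\ell-k)\chi}d(f^kx,f^ky).$$
Both satisfy the triangle inequality. The first is lower semicontinuous with values in $[0,\infty]$, and the second is continuous. Moreover
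$$D_\chi(f^\ell x,f^\ell y)=\max\{D_\chi^\ell(x,y),\,e^{\ell\chi}D_\chi(x,y)\}.\tag{2.1}$$

Put $W^\chi(x)=\{y:D_\chi(x,y)<\infty\}$. Let $\mu$ be ergodic, and suppose that $\chi$ is not one of its exponents. For $\mu$-almost every $x$, the set $W^\chi(x)$ is the fast unstable manifold tangent to the Oseledets spaces of exponents greater than $\chi$. It is a point if there are none. Let $d^\chi$ be its intrinsic distance, and put
$$V(x,n,r)=\{y\in W^\chi(x):d^\chi(f^kx,f^ky)<r\text{ for }0\le k\le n\}.$$

Take a measurable partition $\xi$ subordinate to $W^\chi$. This means that almost every atom $\xi(x)$ lies in $W^\chi(x)$ and contains a neighborhood of $x$ there. Let $\mu_x$ be the conditional measure on $\xi(x)$.

We use the following results of Ledrappier–Young [LY] and Barreira–Pesin–Schmeling [BPS]. See Brown [Br] for $C^{1+\alpha}$ regularity.

**Theorem 2.1.** *Let $\mu$ be a hyperbolic ergodic measure.*

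1. *There is a number $H_\mu(\chi)\in[0,h_\mu(f)]$ such that, for almost every $x$,*
$$\lim_{r\to0}\liminf_{n\to\infty}-\tfrac1n\log\mu_x(V(x,n,r))=\lim_{r\to0}\limsup_{n\to\infty}-\tfrac1n\log\mu_x(V(x,n,r))=H_\mu(\chi).$$
*The function $H_\mu$ is nonincreasing and constant between consecutive exponents. It equals $h_\mu(f)$ below the least positive exponent, and $0$ above the greatest.*
2. *The measure $\mu$ is exact dimensional, and $\dim_H\mu=\dim^u\mu+\dim^s\mu$. Here*
$$\dim^u\mu=\int_0^\infty\frac{h_\mu(f)-H_\mu(\chi)}{\chi^2}\,d\chi,\tag{2.2}$$
*and $\dim^s\mu$ is the same quantity for $f^{-1}$.*

Formula (2.2) is the usual sum $\sum_i(h_i-h_{i-1})/\lambda_i$ written as an integral. It shows that $\dim_H\mu=0$ if $h_\mu(f)=0$, and otherwise that
$$\dim_H\mu\le c(\mu)\,h_\mu(f).\tag{2.3}$$

### 2.3 Pesin blocks and shadowing

Let $\mu$ be a hyperbolic ergodic measure, and let $2\kappa$ be the least modulus of its exponents. Let $\mathcal X\subset(0,\infty)$ be a finite set such that no element of $\pm\mathcal X$ is an exponent of $\mu$.

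**Proposition 2.2.** *Given $\varepsilon>0$, there are a compact set $P$ with $\mu(P)>1-\varepsilon$, constants $\delta_0>0$ and $C_0>1$, and for every small $\eta>0$ a number $\beta>0$, with the following properties. Let $N\ge1$, and let $E\subset P\cap f^{-N}P$ be a finite set with $\operatorname{diam}(E\cup f^NE)<\beta$.*

**(P1)** *There is a continuous map $\pi:E^{\mathbb Z}\to M$ with $\pi\circ\sigma=f^N\circ\pi$ and*
$$d(f^k\pi(\underline x),f^kx_0)\le\eta\,e^{-\kappa\min\{k,N-k\}}\qquad(0\le k\le N).$$
*The set $\bigcup_kf^k\pi(E^{\mathbb Z})$ is hyperbolic. No element of $\pm\mathcal X$ is an exponent of an ergodic measure on it.*

**(P2)** *Let $z\in P$, or let $z=f^k\pi(\underline x)$ with $0\le k\le N$ and $f^kx_0\in P$. For $\chi\in\mathcal X$, the set $W^\chi(z)$ is an immersed manifold. If $y\in W^\chi(z)$ and $\min\{D_\chi(z,y),d^\chi(z,y)\}\le\delta_0$, then*
$$D_\chi(z,y)\le C_0\,d(z,y),\qquad \sup_{n\ge0}d^\chi(f^{-n}z,f^{-n}y)\le C_0\,d(z,y).$$
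*The same holds for $f^{-1}$.*

This is Katok's construction, carried out in Lyapunov charts adapted to the full Oseledets splitting; see [KM] and [ACW, Section 8]. We recall why the constants are uniform.

Take charts with tempering rate $\gamma$, where $\gamma$ is much smaller than $\kappa$, than $\min\mathcal X$, and than the distance from $\pm\mathcal X$ to the exponents. Let $P$ be a compact set on which the charts have uniform size and vary continuously.

Along a concatenation of segments from $E$, the map $f$ reads in the charts as a sequence of small Lipschitz perturbations of block diagonal linear maps. There are errors $O(\beta)$ at the junctions. At time distance $n$ from a visit to $P$, the size and distortion of the charts deteriorate by at most $e^{\gamma n}$.

The shadowing lemma for this sequence gives a solution decaying at rate $\kappa$ away from the junctions, so the solution stays well inside the charts. Together with invariant cones this gives (P1). A backward orbit that approaches it at rate $\chi$, starting within $\delta_0$, also stays inside the charts. The Hadamard–Perron theorem at the spectral gap containing $\chi$ then gives (P2).

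## 3 Dimension-dense horseshoes

### 3.1 Two lemmas

The first lemma extends a covering estimate from typical points to an open set. Let $\varepsilon,P,\delta_0,C_0$ be as in Proposition 2.2, and fix $\chi\in\mathcal X$.

**Lemma 3.1.** *There is $\delta\in(0,\delta_0]$ with the following property. For every large $\ell$ there are a compact set $G\subset P\cap f^{-\ell}P$ with $\mu(G)>1-3\varepsilon$, and a neighborhood $U$ of $G$, such that every $Y\subset U$ of $D_\chi$-diameter at most $\delta$ is a union of at most*
$$Q=e^{\ell(H_\mu(\chi)+\varepsilon)}$$
*sets of $D^\ell_\chi$-diameter at most $\delta/C_0$.*

*Proof.* Choose $\delta$ so that, outside a set of measure less than $\varepsilon/2$, the atom $\xi(x)$ contains the closed $d^\chi$-ball of radius $C_0\delta$ about $x$. Put $r=\delta/(6C_0^2)$. By Theorem 2.1(1) and monotonicity in $r$, for large $\ell$ we have
$$\mu_x(V(x,\ell,r))\ge1/Q$$
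outside a set of measure less than $\varepsilon/2$. Choose a compact set $G\subset P\cap f^{-\ell}P$, with $\mu(G)>1-3\varepsilon$, on which both properties hold.

Call a set *spread* if any two distinct points $x,y$ of it satisfy
$$D_\chi(x,y)\le\delta,\qquad D^\ell_\chi(x,y)\ge\delta/(2C_0).$$
By (P2), a spread subset of $G$ lies in a single atom of $\xi$. If $x\in G$ and $y\in V(x,\ell,r)$, then (P2) at $f^\ell x$ and (2.1) give
$$D_\chi^\ell(x,y)\le C_0r=\delta/(6C_0).$$
So the sets $V(x,\ell,r)$ centered at the points of a spread subset of $G$ are disjoint. Hence such a subset has at most $Q$ points.

Being spread is a closed condition on tuples, because $D_\chi$ is lower semicontinuous and $D_\chi^\ell$ is continuous. By compactness, some neighborhood $U$ of $G$ contains no spread set with more than $Q$ points. Given $Y$, take a maximal spread subset of $Y$. The $D^\ell_\chi$-balls of radius $\delta/(2C_0)$ about its points cover $Y$. ∎

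The second lemma gives an open set of small content whose complement is approached only slowly by typical orbits.

**Lemma 3.2.** *Let $\zeta>0$. There is an open set $O$ with $\mathcal H^{\dim_H\mu+\zeta}_\infty(O)<\zeta$ such that, for almost every $x$, there is $b(x)>0$ with*
$$B\big(f^nx,\,b(x)e^{-\kappa|n|}\big)\subset O\qquad\text{for all }n\in\mathbb Z.$$

*Proof.* Put $a=\dim_H\mu+\zeta/2$. By exact dimensionality, there are $r_0>0$ and a set $G'$ of positive measure on which $\mu(B(x,r))\ge r^a$ for all $r\le r_0$. So $G'$ is covered by at most $(r/2)^{-a}$ balls of radius $r$, for every $r\le r_0$.

Let $L_0\ge1$ be a Lipschitz constant of $f^{-1}$. Put $r_j=r_*e^{-Rj}$ with $r_*\le r_0$, and let $O_j$ be the open $r_j$-neighborhood of $f^{-j}G'$. Then $O_j$ is covered by $(r_jL_0^{-j}/2)^{-a}$ balls of radius $2r_j$. Therefore
$$\mathcal H^{a+\zeta/2}_\infty(O_j)\le C\,L_0^{ja}\,r_j^{\zeta/2}.$$
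Taking $R$ large and then $r_*$ small, the set $O=\bigcup_{j\ge0}O_j$ has content less than $\zeta$.

Let $T(x)=\min\{j\ge0:f^jx\in G'\}$. Then $B(x,r_{T(x)})\subset O$. Almost every orbit visits $G'$ with a positive limiting frequency in both time directions, so $T(f^nx)=o(|n|)$. The lemma follows. ∎

### 3.2 Proof of Theorem C

**Step 1. Reduction of item 2.** Let $\lambda_1>\dots>\lambda_u$ be the positive exponents of $\mu$. For small $\tau>0$ put $\chi_i=\lambda_i+\tau$, and set $\chi_0=\lambda_0=\infty$. Suppose that a hyperbolic ergodic measure $\nu$ satisfies
$$H_\nu(\chi_i)\le H_\mu(\chi_i)+\tau\qquad(1\le i\le u).\tag{3.1}$$
The integrand in (2.2) is nonnegative and $H_\nu$ is nonincreasing. Hence
$$\dim^u\nu\ge\sum_{i=1}^u\big(h_\nu(f)-H_\mu(\chi_i)-\tau\big)\Big(\frac1{\chi_i}-\frac1{\chi_{i-1}}\Big).$$
On the other hand,
$$\dim^u\mu=\sum_{i=1}^u\big(h_\mu(f)-H_\mu(\chi_i)\big)\Big(\frac1{\lambda_i}-\frac1{\lambda_{i-1}}\Big).$$
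Since $h_\nu(f)\le h_{top}(f)<\infty$, it follows that
$$\dim^u\nu\ge\dim^u\mu-\frac{h_\mu(f)-h_\nu(f)}{\lambda_u}-O(\tau),$$
uniformly in $\nu$.

Thus item 2 follows from (3.1) and its analogue for $f^{-1}$, for a suitably small $\tau$. Fix such a $\tau$. Let $\mathcal X$ consist of the numbers $\chi_i$ for $f$ and for $f^{-1}$. We may assume that no element of $\pm\mathcal X$ is an exponent of $\mu$.

**Step 2. Construction of the horseshoe.** Let $L$ be the product of $e^{\max\mathcal X}$ and a Lipschitz constant, at least $1$, for both $f$ and $f^{-1}$. Choose $\varepsilon>0$ with
$$(4+4m\log L)\,\varepsilon\le\tau,\qquad 2\varepsilon<\min\{1,\zeta,h_\mu(f)\}.$$
Take $P,\delta_0,C_0$ from Proposition 2.2.

We treat one $\chi\in\mathcal X$ for $f$. The finitely many conditions for the other elements of $\mathcal X$, and for $f^{-1}$, are imposed at the same time.

Take $\delta$ from Lemma 3.1. There is $C_1\ge1$ such that, for every $g\ge0$, the manifold $M$ is a union of at most $C_1L^{mg}$ sets of diameter at most $\delta L^{-g}/C_0$. Fix $\ell$ so large that Lemma 3.1 applies, that $C_1^{1/\ell}\le e^\varepsilon$, and that
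$$\sum_{q\le N/\ell}\binom Nq\le e^{\varepsilon N}\quad\text{for all large }N.$$
Let $G,U,Q$ be given by Lemma 3.1, and $O$ by Lemma 3.2.

By Lemma 3.2 and the Brin–Katok theorem, there are $b,\delta_1,n_1>0$ and a set $A\subset P\cap\operatorname{supp}\mu$ of positive measure on which $b(x)\ge b$ and
$$\mu(B_n(x,\delta_1))\le e^{-n(h_\mu(f)-\varepsilon)}\qquad(n\ge n_1).$$
Here $B_n$ denotes a Bowen ball. Choose $\eta<\min\{b,\delta_1/3,\zeta\}$ so small that the closed $\eta$-neighborhood of $G$ lies in $U$, and that $\rho(\delta_x,\delta_y)<\zeta/3$ whenever $d(x,y)\le\eta$. Take the corresponding $\beta$, and a set $B\subset A$ of positive measure and diameter less than $\beta$.

By the mean ergodic theorem, there are arbitrarily large $N$ with $\mu(B\cap f^{-N}B)\ge\mu(B)^2/2$. They can be taken to be multiples of any given integer. For large such $N$, Birkhoff's theorem gives a subset of $B\cap f^{-N}B$, of measure at least $\mu(B)^2/4$, whose points satisfy
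$$\#\{0\le k<N:f^kx\notin G\}\le4\varepsilon N,\qquad \rho\Big(\frac1N\sum_{k<N}\delta_{f^kx},\,\mu\Big)<\frac\zeta3.\tag{3.2}$$
Let $E$ be a maximal subset of it whose points are at Bowen distance at least $\delta_1$ at time $N$. Then
$$\#E\ge\tfrac14\mu(B)^2e^{N(h_\mu(f)-\varepsilon)}.$$

Put $\Lambda_0=\pi(E^{\mathbb Z})$ and $\Lambda=\bigcup_{k<N}f^k\Lambda_0$. Since $3\eta<\delta_1$, the map $\pi$ is injective. So $\Lambda$ is a horseshoe in the $\zeta$-neighborhood of $\operatorname{supp}\mu$. For large $N$, item 1 follows from the bound on $\#E$ and from (3.2).

For $x\in E$, both $x$ and $f^Nx$ lie in $A$. Since $\eta<b$, property (P1) gives $\Lambda\subset O$. This is item 3.

Suppose now that $\mu$ is carried by a horseshoe $\Lambda'$ with base $\Lambda_0'$ and period $N'$. Take $B\subset\Lambda_0'$, and take $N$ a multiple of $N'$. Concatenations of segments from $E$ are then $\beta$-pseudo-orbits of $f^{N'}|_{\Lambda'_0}$. For small $\beta$, they are $\eta$-shadowed under $f$ by points of $\Lambda_0'$. For small $\eta$, these points coincide with the points $\pi(\underline x)$, because $f$ is expansive near the hyperbolic set $\Lambda'$. Hence $\Lambda\subset\Lambda'$.

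**Step 3. Counting along a fast leaf.** Call a set $Y\subset\Lambda_0$ *$k$-small* if $f^kY$ has $D_\chi$-diameter at most $\delta$. We claim that
$$\text{every }0\text{-small set is a union of at most }e^{N(H_\mu(\chi)+\tau)}\text{ sets that are }N\text{-small}.\tag{3.3}$$

Let $z=\pi(\underline x)$. Call $k\in[0,N-\ell]$ *good* for $z$ if $f^kx_0\in G$. Let $a_1$ be the first good time, and let $a_{i+1}$ be the first good time that is at least $a_i+\ell$. This gives intervals $[a_i,a_i+\ell]$ for $1\le i\le q$, where $q\le N/\ell$.

The rest of $[0,N]$ consists of at most $q+1$ gaps. By (3.2), their total length is at most $4\varepsilon N+\ell$. At each endpoint $k$ of an interval or a gap we have $f^kx_0\in P$, so (P2) applies at $f^kz$.

There are at most $e^{\varepsilon N}$ possible lists $(a_i)$. Split the given set according to this list, and consider one part.

*Crossing an interval $[a,a+\ell]$.* Let $Y$ be $a$-small. Since $f^aY\subset U$, Lemma 3.1 splits $Y$ into at most $Q$ sets on which
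$$D_\chi^\ell(f^az,f^az')\le\delta/C_0.$$
On each of them $d(f^az,f^az')\le e^{-\ell\chi}\delta/C_0$. So (P2) gives $D_\chi(f^az,f^az')\le e^{-\ell\chi}\delta$. By (2.1), these sets are $(a+\ell)$-small.

*Crossing a gap $[a,a+g]$.* Let $Y$ be $a$-small. Split it into at most $C_1L^{mg}$ sets whose images under $f^a$ have diameter at most $\delta L^{-g}/C_0$. By (P2), these images have $D_\chi$-diameter at most $\delta L^{-g}$. By (2.1), one iterate of $f$ multiplies $D_\chi$ by at most $L$. So the sets are $(a+g)$-small.

The total number of sets is at most
$$e^{\varepsilon N}\,Q^{N/\ell}\,C_1^{N/\ell+1}\,L^{m(4\varepsilon N+\ell)}.$$
For large $N$ this is at most $\exp\big(N(H_\mu(\chi)+4\varepsilon+4m\varepsilon\log L)\big)$. This proves (3.3).

**Step 4. Proof of (3.1).** Let $\nu$ be an ergodic measure on $\Lambda$, so that $\nu(\Lambda_0)>0$. Suppose that
$$H_\nu(\chi)>H'>H_\mu(\chi)+\tau.$$
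By Theorem 2.1(1), there are $r,n_0>0$ such that the set
$$A'=\{z\in\Lambda_0:\nu_z(V(z,n,r))\le e^{-nH'}\text{ for all }n\ge n_0\}$$
has positive measure.

Choose an atom of the subordinate partition whose conditional measure $\nu_*$ charges $A'$. Its leaf is a countable union of sets of $d^\chi$-diameter at most $\delta/C_0$. By (P2), there is therefore a $0$-small subset $Y$ of $A'$, contained in this atom, with $\nu_*(Y)>0$.

Iterating (3.3), we write $Y$ as a union of at most $e^{nN(H_\mu(\chi)+\tau)}$ sets that are $nN$-small. Split each of them into $C(r)$ sets whose images under $f^{nN}$ have diameter less than $r/C_0$. Here $C(r)$ does not depend on $n$. By (P2), each resulting set lies in $V(z,nN,r)$ for any of its points $z$. Thus
$$\nu_*(Y)\le C(r)\,e^{nN(H_\mu(\chi)+\tau-H')}\longrightarrow0,$$
a contradiction.

This proves (3.1). Reading the segments backwards proves it for $f^{-1}$. ∎

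## 4 Proofs of Theorem A and Corollaries A and B

### 4.1 Proof of Theorem A

Since $\dim_H\mu>0$, we have $h_\mu(f)>0$. Call a horseshoe *admissible* if it carries an ergodic measure of dimension greater than $t$.

Apply Theorem C to a hyperbolic ergodic measure of dimension greater than $t$. If the accuracy is fine enough, the resulting horseshoe is admissible: by items 1 and 2, its measure of maximal entropy has dimension greater than $t$.

In particular, $\mu$ gives an admissible horseshoe $\Lambda_1$ in the $\zeta$-neighborhood of $\operatorname{supp}\mu$, all of whose invariant measures are $\zeta$-close to $\mu$. By uniform hyperbolicity, the numbers $c(\nu')$ for ergodic measures $\nu'$ on $\Lambda_1$ are bounded by a constant $c$.

Put $\delta_n=2^{-n}$. Suppose that an admissible horseshoe $\Lambda_n\subset\Lambda_1$ has been constructed. Define
$$s_n=\inf\{h_{\nu'}(f):\nu'\text{ ergodic on }\Lambda_n,\ \dim_H\nu'>t\}.$$
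Choose an ergodic measure $\nu_n$ on $\Lambda_n$ with $\dim_H\nu_n>t$ and $h_{\nu_n}(f)<s_n+\delta_n$. We claim that
$$t<\dim_H\nu_n\le t+2c\,\delta_n.\tag{4.1}$$

Suppose that the upper bound fails. Then $h_{\nu_n}(f)>2\delta_n$ by (2.3). Apply Theorem C to $\nu_n$ inside $\Lambda_n$, with accuracy less than $\min\{\delta_n,c\delta_n\}$. The resulting horseshoe carries an ergodic measure $\nu'$ with
$$h_{\nu'}(f)=h_{\nu_n}(f)-\delta_n<s_n.$$
Item 2 gives $\dim_H\nu'\ge\dim_H\nu_n-2c\delta_n>t$. This contradicts the definition of $s_n$ and proves (4.1).

Now apply Theorem C to $\nu_n$ inside $\Lambda_n$, with an accuracy $\zeta_n<\delta_n$ so fine that the resulting horseshoe $\Lambda_{n+1}$ is admissible. This completes the induction.

Let $K'=\bigcap_n\Lambda_n$. Every invariant measure on $K'$ is within $\zeta_n$ of $\nu_n$. So $K'$ carries exactly one invariant measure $\nu$, and $\nu_n\to\nu$. Its support $K$ is minimal and uniquely ergodic.

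*Upper bound.* Item 3 gives $\mathcal H_\infty^{\dim_H\nu_n+\zeta_n}(K)<\zeta_n$ for every $n$. By (4.1), the exponents here tend to $t$. Hence $\dim_HK\le t$.

*Lower bound.* For $j\ge n$, the measure $\nu_j$ lives on $\Lambda_n$ and has dimension greater than $t$. So $h_{\nu_j}(f)\ge s_n$. Upper semicontinuity of entropy on $\Lambda_1$ gives
$$h_\nu(f)\ge s_n>h_{\nu_n}(f)-\delta_n.$$
Since $\nu$ is an ergodic measure on $\Lambda_{n+1}$, item 2 gives
$$\dim_H\nu\ge\dim_H\nu_n-c\,\delta_n-\zeta_n.$$
Letting $n\to\infty$, we get $t\le\dim_H\nu\le\dim_HK\le t$. ∎

### 4.2 Proofs of the corollaries

All ergodic measures of an Axiom A diffeomorphism are hyperbolic, so Theorem A gives $[0,D)\subset\mathcal D^e(f)$. A countable convex combination of ergodic measures whose dimensions tend to $D$ has dimension $D$.

Conversely, the pointwise dimension of a hyperbolic invariant measure equals, almost everywhere, the dimension of the ergodic component of the point [BPS, Section 7]. So no invariant measure has dimension greater than $D$. This proves Corollary A.

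An absolutely continuous measure has dimension $m$, so Corollary B follows directly from Theorem A. ∎

## 5 Proof of Theorem B

We perturb a carpet in which two of the three pieces lie in the same column. After the perturbation, these pieces remain aligned only on a nowhere dense set of itineraries. This set has positive measure for the measure of maximal entropy, but measures of almost maximal entropy can avoid it.

### 5.1 The repeller

Let $\Sigma=\{0,1,2\}^{\mathbb N_0}$, with uniform Bernoulli measure $\mu_0$. For $n\ge4$, let $A_n$ be the set of sequences in which a block of $n$ consecutive symbols $2$ starts at one of the positions $0,\dots,2^n-1$. Put
$$B_n=A_n\setminus\bigcup_{4\le k<n}A_k,\qquad Z=\Sigma\setminus\bigcup_{n\ge4}A_n.$$
The sets $B_n$ are clopen. Membership in $B_n$ or in $Z$ depends only on the positions of the symbol $2$. Also
$$\mu_0(Z)\ge1-\sum_{n\ge4}(2/3)^n>0.$$

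For $a=0,1,2$ let
$$\psi_a(s)=\frac{(-1)^as}5+\frac{3(a-1)}5 .$$
These maps send $[-1,1]$ onto three disjoint intervals. Their coding map $s:\Sigma\to[-1,1]$ is a homeomorphism onto a Cantor set $S$.

Choose compactly supported smooth functions $g_n$ with $g_n(s(\omega))=1_{B_n}(\omega)$. Given a small $\varepsilon>0$, choose $\varepsilon_n>0$ with $\varepsilon_n\|g_n\|_{C^n}\le\varepsilon2^{-n}$. For parameters $\theta_0,\theta_4,\theta_5,\ldots\in[1,1+\varepsilon]$ define
$$c_0=0,\qquad c_1=\sum_{n\ge4}\varepsilon_n\theta_ng_n,\qquad c_2=\theta_0,$$
$$\phi_a(y,s)=\big(y/4+c_a(s),\ \psi_a(s)\big).$$

The function $c_1$ is smooth, and tends to $0$ in $C^\infty$ as $\varepsilon\to0$. The maps $\phi_a$ contract $[-3,3]\times[-1,1]$ into its interior, with disjoint images. Their inverses define an expanding map, whose repeller $J$ is the attractor of the $\phi_a$.

The coding map $\Pi=(y,s):\Sigma\to J$ is a conjugacy. Its first coordinate is
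$$y(\omega)=\theta_0\sum_{j:\,\omega_j=2}4^{-j}+\sum_{n\ge4}\varepsilon_n\theta_n\sum_{j:\,\omega_j=1,\ \sigma^{j+1}\omega\in B_n}4^{-j}.\tag{5.1}$$

The derivatives $D\phi_a$ are triangular, with diagonal entries $1/4$ and $\pm1/5$. So the image under $\Pi$ of a cylinder of length $n$ has diameter at most $C4^{-n}$. Put $D_0=\log3/\log4<1$. Then $\dim_HJ\le D_0$. The Shannon–McMillan–Breiman theorem also gives
$$\dim_H\Pi_*\nu\le h_\nu(\sigma)/\log4\qquad\text{for every ergodic }\nu.\tag{5.2}$$

### 5.2 Two lemmas

**Lemma 5.1.** *For all parameters, the upper pointwise dimension of $\Pi_*\mu_0$ is almost everywhere bounded by a constant smaller than $D_0$.*

*Proof.* Let
$$I(\omega)=\{j:\omega_j\ne2,\ \sigma^{j+1}\omega\in Z\}.$$
For $\mu_0$-almost every $\omega$, this set has density $p=\frac23\mu_0(Z)>0$. By (5.1), exchanging $0$ and $1$ at positions in $I(\omega)$ does not change $y(\omega)$.

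Given $n$, put $k=\lceil n\log4/\log5\rceil$. Exchanges at positions in $I(\omega)\cap[k,n)$ change $s(\omega)$ by at most $2\cdot5^{-k}\le2\cdot4^{-n}$. They produce $2^{p(n-k)+o(n)}$ distinct cylinders of length $n$, whose images all lie within $C'4^{-n}$ of $\Pi(\omega)$. Therefore
$$\Pi_*\mu_0\big(B(\Pi\omega,C'4^{-n})\big)\ge3^{-n}\,2^{p(n-k)+o(n)}.$$
So the upper pointwise dimension is at most
$$D_0-\frac p2\Big(1-\frac{\log4}{\log5}\Big).\qquad∎$$

For $n\ge4$, let $\varpi_n$ be the product measure on $\Sigma$ defined as follows. The positions congruent to $0,\dots,n-1$ modulo $2^n$ carry the symbol $2$, and all other positions carry uniformly distributed symbols. Put $q_n=1-n2^{-n}$. The average $\nu_n$ of the $2^n$ shifts of $\varpi_n$ is ergodic and has entropy $q_n\log3$.

Let the parameters be independent and uniformly distributed in $[1,1+\varepsilon]$. The next lemma uses the classical energy and transversality argument [Ka, PS].

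**Lemma 5.2.** *For almost all parameters and every $n$, the lower pointwise dimension of $\Pi_*\varpi_n$ is almost everywhere at least $q_nD_0$.*

*Proof.* Every shift of a sequence in $\operatorname{supp}\varpi_n$ lies in $A_n\subset B_4\cup\dots\cup B_n$.

Let $\omega\ne\omega'$ lie in this support and first differ at position $j$. By (5.1), the difference $y(\omega)-y(\omega')$ is linear in the parameters. Each coefficient is a positive constant times a series $\sum_ie_i4^{-i}$ with $e_i\in\{0,\pm1\}$. We find a parameter for which $e_j\ne0$.

- If one of $\omega_j,\omega'_j$ is $2$, take $\theta_0$.
- Otherwise we may assume that $\omega_j=1$ and $\omega'_j=0$. Take $\theta_l$, where $l\le n$ is determined by $\sigma^{j+1}\omega\in B_l$.

A series of this form with $e_j\neq0$ has modulus at least $\frac234^{-j}$. So the chosen coefficient has modulus at least $b_n4^{-j}$, where $b_n>0$ depends only on $n$. Integrating first in that parameter gives, for $0<u<1$,
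$$\mathbb E\,|y(\omega)-y(\omega')|^{-u}\le C(n,u)\,4^{uj}.$$

Two independent $\varpi_n$-random sequences agree in their first $j$ places with probability at most $3^n3^{-q_nj}$. Hence, for $u<q_nD_0$,
$$\mathbb E\iint|\Pi\omega-\Pi\omega'|^{-u}\,d\varpi_n\,d\varpi_n\le C\sum_j4^{uj}3^{-q_nj}<\infty.$$
Finite $u$-energy implies that the lower pointwise dimension is almost everywhere at least $u$. Now let $u$ and $n$ range over countable sets. ∎

### 5.3 Proof of Theorem B(1)

Fix parameters as in Lemma 5.2. Since $\varpi_n\le2^n\nu_n$, we have
$$\dim_H\Pi_*\nu_n\ge q_nD_0\longrightarrow D_0.$$
So $\dim_HJ=D_0$, and this number is the supremum of the dimensions of ergodic measures.

By (5.2), an ergodic measure of dimension $D_0$ must have entropy $\log3$, so it must be $\Pi_*\mu_0$. Lemma 5.1 excludes this. As $\varepsilon\to0$, the maps $\phi_a$ converge in $C^\infty$ to diagonal affine maps. ∎

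**Remark 5.3.** The measures $\nu_n$ converge to $\mu_0$ weakly and in entropy, and all measures on $J$ have the same exponents. Yet the dimensions of $\Pi_*\nu_n$ do not converge to that of $\Pi_*\mu_0$.

### 5.4 Proof of Theorem B(2)

Let $h$ be Smale's horseshoe map with three legs. It embeds a closed disc $\mathbb D\supset[-1,1]^2$ smoothly into its interior, and
$$h(x,s)=(\psi_a^{-1}x,\ \psi_as)\qquad\text{on the strip }\psi_a([-1,1])\times[-1,1].$$
Every orbit that leaves these three strips converges to one of two hyperbolic sinks.

Choose a smooth function $c$ on $\mathbb D$, with $|c|\le2$, that equals $c_a(s)$ on the $a$-th strip. Put
$$F(x,s,y)=\big(h(x,s),\ y/4+c(x,s)\big).$$
This is an orientation-preserving embedding of the ball $\mathbb D\times[-3,3]$ into its interior. Extend it to a diffeomorphism of $S^3$ for which all points outside the ball converge backwards to a hyperbolic source.

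Over the strips, $F$ is the product of $\psi_a^{-1}$ and $\phi_a$. So its nonwandering set consists of three hyperbolic fixed points and the horseshoe $S\times J$, and $F$ satisfies Axiom A. In the two-sided coding of this horseshoe, the future determines the coordinate in $S$ and the past determines the coordinate in $J$.

Fixing $n$ past symbols and $\lceil n\log4/\log5\rceil$ future symbols determines a point up to $C4^{-n}$. As in (5.2), every ergodic measure $\nu$ therefore satisfies
$$\dim_H\nu\le h_\nu(F)\Big(\frac1{\log4}+\frac1{\log5}\Big)\le D.$$

Equality could hold only for the uniform Bernoulli measure. That measure is the product of $\Pi_*\mu_0$ and the natural measure on $S$, whose pointwise dimension is $\log3/\log5$. By Lemma 5.1, its dimension is less than $D$.

Finally, continue the periodic pattern defining $\varpi_n$ from the past to the future. This gives a Bernoulli measure for $F^{2^n}$. It is the product of $\Pi_*\varpi_n$ and a measure on $S$ of pointwise dimension $q_n\log3/\log5$. By Lemma 5.2, its $F$-invariant average is an ergodic measure of dimension at least $q_nD$.

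So the supremum $D$ is not attained, and Corollary A completes the proof. ∎

## 6 Question

The example in Section 5 uses a perturbation that vanishes exactly on a prescribed Cantor set, and it needs the gaps of a horseshoe. What remains of Question 1 for Axiom A systems is the endpoint.

**Question 2.** Does a typical Axiom A diffeomorphism have an ergodic measure of maximal dimension? Does every transitive $C^{1+\alpha}$ Anosov diffeomorphism have one?
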